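\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, mathtools, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\Cliff}{Cliff}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}

\title{On Wahl's Conjecture for Curves on Regular Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Wahl conjectured in 1990 that the Gaussian map of a smooth curve $C$ of large genus on a regular surface $X$ has corank at least $h^0(X,-K_X)$. We prove this for all curves of genus at least $5$, and this bound on the genus is optimal. The inequality remains true with $h^0(C,-K_X|_C)$ in place of $h^0(X,-K_X)$. We also prove Wahl's inequality on irregular surfaces, with two necessary exceptions: abelian surfaces and sections of rulings.
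\end{abstract}
\maketitle

\section{Introduction}

\noindent Wahl's conjecture on curves on regular surfaces concerns the Gaussian map, or Wahl map,
$$
\Phi_C\colon \bigwedge\nolimits^2H^0(C,\omega_C)\to H^0(C,\omega_C^3),\qquad \alpha\wedge\beta\mapsto \alpha\,d\beta-\beta\,d\alpha,
$$
of a smooth complex projective curve $C$. It asserts that for every regular surface $X$ there is an integer $g_0$ such that
\begin{equation}\label{eqn:wahl}
\cork\Phi_C\geq h^0(X,-K_X)
\end{equation}
for all smooth curves $C\subset X$ of genus at least $g_0$ \cite{Wahl90}, see also \cite[Conjecture~5.4]{Guerrero}. By contrast, $\Phi_C$ is surjective for the general curve of genus $10$ or at least $12$ \cite{CHM}. On K3 surfaces, \eqref{eqn:wahl} is the non-surjectivity theorem of Wahl \cite{Wahl87}, of which Beauville--M\'erindol gave a second proof \cite{BM}. Wahl \cite{Wahl90} computed the corank for smooth plane curves, and Duflot--Miranda \cite{DM} for curves on Hirzebruch surfaces. Ciliberto--Dedieu--Sernesi obtained the predicted bound $10-a$ for the normalizations of certain plane curves with $a\leq 9$ singular points \cite[Section~9]{CDS}. Recently, Guerrero-Castillo verified \eqref{eqn:wahl} for the normalizations of certain nodal curves on Hirzebruch surfaces \cite{Guerrero}.

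\noindent We prove the conjecture with $g_0=5$ for every regular surface, and we extend it to surfaces of positive irregularity $q=h^1(X,\O_X)$. No assumption is made on the generality, the positivity or the Clifford index of the curve.

\begin{theorem}\label{thm:intro}
Let $C$ be a smooth curve of genus $g\geq 5$ on a smooth projective surface $X$. Then $\cork\Phi_C\geq h^0(X,-K_X)$ in each of the following cases:
\begin{enumerate}[(i)]
\item $q=0$;
\item $q\geq 1$, the surface $X$ is not abelian, and $C$ is not a section of a ruling of $X$.
\end{enumerate}
\end{theorem}

\noindent If $\Cliff(C)\geq 3$, the inequality comes from a natural injection of $H^0(X,-K_X)$ into the dual of the cokernel of $\Phi_C$, see Corollary~\ref{cor:injection}. On regular surfaces, one may even count the anticanonical sections that exist only along the curve.

\begin{theorem}[{Corollary~\ref{cor:main}}]\label{thm:introRestricted}
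Let $C$ be a smooth curve of genus $g\geq 5$ on a regular surface $X$. Then
$$
\cork\Phi_C\geq h^0(C,-K_X|_C).
$$
In particular, if $C$ is the normalization of a plane curve with $a$ singular points, including infinitely near ones, then $\cork\Phi_C\geq 10-a$.
\end{theorem}

\noindent None of the hypotheses of Theorem~\ref{thm:intro} can be dropped. The inequality \eqref{eqn:wahl} fails for a curve of genus $4$ on the Hirzebruch surface $\mathbb{F}_5$ and for sections of suitable rulings, see Remark~\ref{rem:sharp}. It fails on abelian surfaces because these contain curves of large genus with surjective Wahl map, as shown by Colombo--Frediani--Pareschi \cite{CFP}.

\medskip

\noindent Beauville--M\'erindol \cite{BM} observed that, on a K3 surface, the extension class of the normal sequence of $C$ annihilates the image of $\Phi_C$. On an arbitrary surface, we multiply this class by an anticanonical section $s$. The product $\delta(s)$ is linear in $s$, and it is the class of the normal sequence of $C$ on the blow-up that separates $C$ from the divisor of $s$. Such blow-ups appear in Epema's work on surfaces with canonical hyperplane sections \cite{Epema}, and they are used for plane cubics in \cite[Section~9]{CDS}. From Geiger--Kretschmer \cite{GK} we take the lifting of canonical forms to these blow-ups in positive irregularity, and an argument on the adjoint bundle. The difficulty is that $\delta$ need not be injective. We show that a nonzero element of its kernel forces $\cork\Phi_C\geq g$, by an argument of the type used by Wahl \cite{Wahl87} and L'vovsky \cite{Lvovsky} for extensions of projective varieties. This leaves the case $h^0(C,-K_X|_C)>g$, which we settle by adjunction theory.

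\subsection{Statement on the use of AI}
This paper was written by a language model. The proofs use no computer calculations.

\section{Proofs}

\subsection{Normal sequences and anticanonical sections}
We work over $\mathbb{C}$. The curve $C$ and all surfaces are smooth, connected and projective. A \emph{ruling} of a surface $X$ is a morphism $f\colon X\to B$ onto a smooth curve with general fiber $\P^1$, and $C\subset X$ is a \emph{section} of $f$ if $\deg(f|_C)=1$. For a curve $C$ of genus $g\geq 2$, set $V\coloneqq H^0(C,\omega_C)$ and let
$$
W_C\subseteq H^1(C,\omega_C^{-2})=H^0(C,\omega_C^3)^\vee
$$
be the annihilator of the image of $\Phi_C$, so that $\dim W_C=\cork\Phi_C$.

\noindent Suppose that $C$ is not hyperelliptic, and let $N_C$ be the normal bundle of the canonical curve $C\subset\P\coloneqq\P^{g-1}$. By Max Noether's theorem, the canonical ring $R\coloneqq\bigoplus_mH^0(C,\omega_C^m)$ equals $S/I$, where $S\coloneqq\Sym V$ and $I$ is the homogeneous ideal of $C$. We identify the sections of $N_C(-j)$ with the $S$-linear maps $I\to R$ of degree $-j$. We will use Wahl's exact sequence \cite{Wahl87}
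\begin{equation}\label{eqn:wahlsequence}
0\to V^\vee\to H^0(C,N_C(-1))\xrightarrow{\ \partial\ }W_C\to 0,
\end{equation}
in which $v\in V^\vee$ is sent to the directional derivative $F\mapsto(\partial_vF)|_C$ and $\partial$ is the connecting map of
$$
0\to\omega_C^{-2}\to T_\P(-1)|_C\to N_C(-1)\to 0.
$$
We recall its proof. The Euler sequence and the surjectivity of $V\otimes V\to H^0(C,\omega_C^2)$ give $H^0(C,T_\P(-1)|_C)=V^\vee$. The map $H^1(C,\omega_C^{-2})\to H^1(C,T_\P(-1)|_C)$ is Serre dual to
$$
H^0(C,\Omega^1_\P(2)|_C)=I_2\oplus\bigwedge\nolimits^2V\to H^0(C,\omega_C^3),\qquad\sum\alpha_i\otimes\beta_i\mapsto\sum\alpha_i\,d\beta_i.
$$
The latter map vanishes on $I_2$, so it has the same image as $\Phi_C$, and \eqref{eqn:wahlsequence} follows.

\begin{definition}
Let $C\subset X$ be a curve on a surface and set $P\coloneqq\O_C(-K_X)=N_{C/X}\otimes\omega_C^{-1}$. We denote by
$$
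\delta\colon H^0(C,P)\to H^1(C,\omega_C^{-2})=\Ext^1(\omega_C,T_C)
$$
the connecting map of the twisted normal sequence
\begin{equation}\label{eqn:normal}
0\to\omega_C^{-2}\to T_X|_C\otimes\omega_C^{-1}\to P\to 0.
\end{equation}
Equivalently, $\delta(s)$ is the pullback of the normal sequence of $C\subset X$ along $s\colon\omega_C\to N_{C/X}$. For $s\in H^0(X,-K_X)$, we write $\delta(s)\coloneqq\delta(s|_C)$.
\end{definition}

\noindent For the rest of this subsection we assume:
\begin{itemize}
\item $X$ is not an abelian surface, and $h^0(X,-K_X)>0$;
\item $C\subset X$ has genus $g\geq 2$ and is not a section of a ruling.
\end{itemize}
If $K_X$ is trivial, then $X$ is a K3 surface. Otherwise all plurigenera of $X$ vanish, so $X$ is birationally ruled. Hence either $q=0$, or the Albanese map is a ruling $f\colon X\to B$ over a curve of genus $q$, with $\deg(f|_C)\geq 2$. Using Riemann--Hurwitz in the second case, we always have
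\begin{equation}\label{eqn:qg}
q<g.
\end{equation}

\begin{lemma}\label{lem:restriction}
The restriction map $H^0(X,-K_X)\to H^0(C,P)$ is injective.
\end{lemma}

\begin{proof}
Otherwise $K_X+C\sim-D$ for a divisor $D\geq 0$. The adjunction sequence and \eqref{eqn:qg} give $h^0(X,K_X+C)\geq g-q>0$, so $D=0$. Then $2g-2=(K_X+C).C=0$, a contradiction.
\end{proof}

\noindent The construction in the next proposition and the proof of its part (ii) follow \cite[Proposition~2.1]{GK}.

\begin{proposition}[Separation from an anticanonical divisor]\label{prop:separation}
Let $s\in H^0(X,-K_X)$ be nonzero. There is a composition of point blow-ups $\pi\colon X'\to X$ such that the strict transform $C'\simeq C$ of $C$ has the following properties.
\begin{enumerate}[(i)]
\item There is an isomorphism $N_{C'/X'}\simeq\omega_C$ under which the normal sequence of $C'\subset X'$ has class $\delta(s)$.
\item The restriction map $H^0(X',\O_{X'}(C'))\to H^0(C',N_{C'/X'})\simeq V$ is surjective.
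\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be the divisor of $s$. It does not contain $C$, by Lemma~\ref{lem:restriction}. Suppose $p\in C\cap E$, and let $\pi_1\colon X_1\to X$ be the blow-up of $p$, with exceptional curve $G$. The strict transform of $C$ is $C_1=\pi_1^*C-G$. The divisor $E_1\coloneqq\pi_1^*E-G$ is effective and anticanonical, and $E_1|_{C_1}=E|_C-p$. Moreover, $d\pi_1$ maps $N_{C_1/X_1}$ isomorphically onto $N_{C/X}(-p)\subset N_{C/X}$. After $C.E$ such steps we reach $\pi\colon X'\to X$ and an effective anticanonical divisor $E'$ disjoint from $C'$, and $d\pi$ identifies $N_{C'/X'}$ with $N_{C/X}(-E|_C)$.

This subsheaf of $N_{C/X}$ is also the image of $s|_C\colon\omega_C\to N_{C/X}$, which gives the isomorphism $N_{C'/X'}\simeq\omega_C$. Now $d\pi$ is a morphism from the normal sequence of $C'\subset X'$ to that of $C\subset X$. It is the identity on $T_C$ and equals $s|_C$ on the quotients. This proves (i).

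For (ii), we must show that the map $H^1(X',\O_{X'})\to H^1(X',\O_{X'}(C'))$ given by an equation $t$ of $C'$ is injective. We may assume $q>0$. Let $f'\colon X'\to B$ be the ruling. As $E'$ has degree $2$ on a fiber, one of its components $\Gamma$ dominates $B$. The restriction map
$$
H^1(X',\O_{X'})=H^1(B,\O_B)\to H^1(\Gamma,\O_\Gamma)
$$
is injective, since a multiple of the trace of $\Gamma\to B$ is a left inverse. It factors through $H^1(X',\O_{X'}(C'))$, because $\Gamma$ is disjoint from $C'$ and so $t$ trivializes $\O_{X'}(C')|_\Gamma$. This proves (ii).
\end{proof}

\begin{proposition}\label{prop:dichotomy}
Assume that $C$ is not hyperelliptic. Then $\delta$ maps $H^0(X,-K_X)$ into $W_C$. If $\delta$ is not injective on $H^0(X,-K_X)$, then $H^0(C,N_C(-2))\neq 0$.
\end{proposition}

\begin{proof}
Let $s\in H^0(X,-K_X)$ be nonzero, let $C'\subset X'$ be as in Proposition~\ref{prop:separation}, and let $t\in H^0(X',\O_{X'}(C'))$ be the section defining $C'$. By part (ii) of that proposition, a basis of $V$ lifts to sections $x=(x_1,\dots,x_g)$ of $\O_{X'}(C')$. They define a rational map
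$$
\psi\colon X'\dashrightarrow\P,
$$
which is a morphism near $C'$ and restricts to the canonical embedding on $C'$. Its differential is a morphism from the normal sequence of $C'\subset X'$ to that of $C\subset\P$, equal to the identity on $T_C$. Let $\sigma_1\colon\omega_C\to N_C$ be the induced map of quotients, viewed as a section of $N_C(-1)$. The first normal sequence is the pullback of the second along $\sigma_1$, so
$$
\delta(s)=\partial(\sigma_1)\in W_C.
$$
This proves the first claim. The transpose of $\sigma_1$ is given by pulling back equations of $C$ along $\psi$. Thus, as a map $I\to R$,
$$
\sigma_1(F)=\frac{F(x)}{t}\Big|_{C'}\qquad\text{for all homogeneous }F\in I.
$$

Suppose now that $\delta(s)=0$. By \eqref{eqn:wahlsequence}, there is $v=(v_1,\dots,v_g)\in V^\vee$ with $\sigma_1(F)=(\partial_vF)|_C$ for all $F\in I$. We have
$$
F(x-tv)\equiv F(x)-t\,(\partial_vF)(x)\pmod{t^2}.
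$$
After replacing the lifts $x_i$ by $x_i-v_it$, we may therefore assume that $F(x)$ vanishes to order at least $2$ along $C'$ for every homogeneous $F\in I$.

If all the sections $F(x)$ were zero, then $\psi$ would be a dominant rational map from $X'$ to $C$. Pulling back holomorphic $1$-forms would give $q\geq g$, contrary to \eqref{eqn:qg}. So the minimum $j\geq 2$ of the vanishing orders of the $F(x)$ along $C'$ is finite. The formula
$$
\sigma_j(F)\coloneqq\frac{F(x)}{t^j}\Big|_{C'}
$$
defines a nonzero $S$-linear map $I\to R$ of degree $-j$, that is, a nonzero section of $N_C(-j)$. Its product with a nonzero section of $\omega_C^{j-2}$ is a nonzero section of $N_C(-2)$.
\end{proof}

\begin{corollary}\label{cor:injection}
If $\Cliff(C)\geq 3$, then $\delta\colon H^0(X,-K_X)\to W_C$ is injective.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:dichotomy}, it suffices to recall the standard proof that $H^0(C,N_C(-2))=0$. By the theorems of Petri, Voisin \cite{Voisin} and Schreyer \cite{Schreyer}, the ideal $I$ is generated by quadrics $Q_i$ whose syzygies are generated by linear ones. Let $\sigma\colon I\to R$ have degree $-2$, so that $\sigma(Q_i)\in\mathbb{C}$. For a linear syzygy $\sum\ell_iQ_i=0$, the relation $\sum\ell_i\sigma(Q_i)=0$ holds in $R_1=S_1$. Hence $\sigma$ lifts to a map $I\to S$ of degree $-2$. Since $I$ has height at least $2$, every $S$-linear map $I\to S$ is multiplication by an element of $S$. Therefore $\sigma=0$.
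\end{proof}

\begin{remark}
Some hypothesis is needed in Corollary~\ref{cor:injection}. If $X\to\P^2$ is the double cover branched along a smooth sextic and $C$ is the ramification curve, the covering involution splits the normal sequence, so $\delta=0$. Compare \cite{BM}.
\end{remark}

\subsection{The corank when a normal sequence splits}
We first show that the second alternative in Proposition~\ref{prop:dichotomy} makes the corank large. This concerns the curve alone. Recall that $h^0(C,\omega_C^3)=5g-5$.

\begin{lemma}\label{lem:rank}
Let $U\subseteq V$ be a subspace of dimension at least $2$. Suppose that the image of $C$ under the map defined by $U$ has degree $e$ and geometric genus $\gamma$. Then
$$
\dim\Phi_C\Bigl(\bigwedge\nolimits^2U\Bigr)\leq 2e+\gamma-1.
$$
In particular, $\cork\Phi_C\geq 3g-2$ if $C$ is hyperelliptic.
\end{lemma}

\begin{proof}
Let $\rho\colon C\to\Gamma$ be the map to the normalization of the image, and let $H$ be the hyperplane bundle on $\Gamma$. Every element of $U$ has the form $b\cdot\rho^*u$ with $u\in H^0(\Gamma,H)$, where $b$ is an equation of the base divisor of $U$. We have
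$$
\Phi_C(b\,\rho^*u\wedge b\,\rho^*u')=b^2\,\rho^*(u\,du'-u'\,du),
$$
and $u\,du'-u'\,du$ lies in $H^0(\Gamma,\omega_\Gamma\otimes H^2)$, which has dimension $2e+\gamma-1$. If $C$ is hyperelliptic, take $U=V$. Then $e=g-1$ and $\gamma=0$, so $\Phi_C$ has rank at most $2g-3$.
\end{proof}

\begin{proposition}\label{prop:largecorank}
Let $C$ be a non-hyperelliptic curve of genus $g\geq 5$ with $H^0(C,N_C(-2))\neq 0$. Then $\cork\Phi_C\geq g$.
\end{proposition}

\begin{proof}
Let $\sigma$ be a nonzero section of $N_C(-2)$. We are done if the map
$$
V\to W_C,\qquad\alpha\mapsto\partial(\alpha\sigma),
$$
is injective. Otherwise, by \eqref{eqn:wahlsequence}, there are a nonzero $\alpha\in V$ and a vector $v\in V^\vee$ with $\alpha\sigma=\partial_v$ as maps $I\to R$. Since $\alpha\sigma\neq 0$, we have $v\neq 0$. For every quadric $Q\in I_2$, we get the equality of linear forms
$$
\partial_vQ=\sigma(Q)\,\alpha,\qquad\text{where }\sigma(Q)\in\mathbb{C}.
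$$
Let $U\coloneqq\ker(v)\subset V$. A quadric with $\partial_vQ=0$ lies in $\Sym^2U$, so $I_2\cap\Sym^2U$ has codimension at most $1$ in $I_2$. Let $Z\subset\P^{g-2}$ be the image of $C$ under the map defined by $U$. It is an integral nondegenerate curve. As $\dim I_2=\binom{g-2}{2}$, its Hilbert function satisfies
$$
h_Z(1)=g-1,\qquad h_Z(2)\leq\binom{g}{2}-\binom{g-2}{2}+1=2g-2.
$$

Let $e$ be the degree of $Z$. A general hyperplane section of $Z$ consists of $e$ points in linearly general position in $\P^{g-3}$, and these impose at least $\min\{e,2g-5\}$ conditions on quadrics \cite[Chapter~III, \S\S1--2]{ACGH}. Hence
$$
\min\{e,2g-5\}\leq h_Z(2)-h_Z(1)\leq g-1.
$$
Since $g\geq 5$, we have $2g-5>g-1$, and so $e\leq g-1$. The hyperplane bundle on the normalization of $Z$ has at least $g-1$ sections and degree $e<2(g-2)$. It is nonspecial by Clifford's theorem, so Riemann--Roch shows that $Z$ has geometric genus $\gamma\leq e-(g-2)\leq 1$.

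By Lemma~\ref{lem:rank}, the image of $\bigwedge^2U$ under $\Phi_C$ has dimension at most $2g-2$. The subspace $\bigwedge^2U$ has codimension $g-1$ in $\bigwedge^2V$, so $\Phi_C$ has rank at most $3g-3$. Thus $\cork\Phi_C\geq 2g-2\geq g$.
\end{proof}

\noindent It remains to bound $h^0(C,P)$ from above. We use the adjoint bundle, as in the proof of \cite[Corollary~2.15]{GK}.

\begin{lemma}\label{lem:adjoint}
Let $X$ be any surface and $C\subset X$ a curve of genus $g\geq 2$ which is not a section of a ruling, with $h^0(C,P)>0$. Let $X\to Y$ be obtained by successively contracting $(-1)$-curves disjoint from $C$ until there are none left, and set $L\coloneqq K_Y+C$. Then $L$ is nef, and:
\begin{enumerate}[(i)]
\item if $L^2>0$, the restriction map $H^0(Y,-K_Y)\to H^0(C,P)$ is surjective;
\item if $L^2=0$, then $Y$ has a ruling of degree $2$ on $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
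The map $X\to Y$ is an isomorphism near $C$, so $P=\O_C(-K_Y)$. We have $C^2=2g-2+\deg P>0$, hence $C$ is nef and big on $Y$.

Some positive multiple of $L$ is effective. Indeed, if $Y$ is not birationally ruled, this already holds for $K_Y$. If $Y$ is birationally ruled, then $q<g$ as in \eqref{eqn:qg}, and $h^0(Y,L)\geq g-q>0$. An irreducible curve $\Gamma$ with $L.\Gamma<0$ would therefore satisfy $\Gamma^2<0$ and $K_Y.\Gamma<-C.\Gamma\leq 0$. It would be a $(-1)$-curve with $C.\Gamma=0$, and $Y$ has no such curve. So $L$ is nef.

If $L^2>0$, then $H^1(Y,-K_Y-C)=H^1(Y,-L)=0$ by Kawamata--Viehweg vanishing, which gives (i). Suppose $L^2=0$. Since $L$ is nef and $L-K_Y$ is nef and big, $L$ is semi-ample by the basepoint-free theorem \cite[Theorem~3.3]{KM}. As $L.C=2g-2>0$, a multiple of $L$ defines a fibration over a curve with connected fibers. A general fiber $G$ satisfies $G^2=L.G=0$, and $C.G>0$ by the Hodge index theorem. Thus $K_Y.G=-C.G<0$. By adjunction, $G\simeq\P^1$ and $C.G=2$.
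\end{proof}

\begin{lemma}\label{lem:bound}
In the situation of Lemma~\ref{lem:adjoint}, assume $h^0(C,P)>g$. Then $P$ is nonspecial, $Y$ is rational, and
$$
h^0(C,P)\leq
\begin{cases}
g+7&\text{if $C$ is hyperelliptic,}\\
K_Y^2+1&\text{otherwise.}
\end{cases}
$$
\end{lemma}

\begin{proof}
A special line bundle is a subsheaf of $\omega_C$, so it has at most $g$ sections. Hence $P$ is nonspecial, of positive degree. In particular $K_Y.C<0$ with $C$ nef, so $Y$ is birationally ruled. By adjunction, $L^2=K_Y^2+K_Y.C+2g-2$, and Riemann--Roch on $C$ gives
\begin{equation}\label{eqn:h0P}
h^0(C,P)=g-1+K_Y^2-L^2.
\end{equation}
Since $L^2\geq 0$, we get $K_Y^2\geq 2$. Irrational ruled surfaces have $K^2\leq 0$, so $Y$ is rational.

If $C$ is hyperelliptic, it is not a smooth plane curve. Then $K_Y^2\leq 8$, and \eqref{eqn:h0P} gives the first bound. If $C$ is not hyperelliptic, then $L^2>0$ by Lemma~\ref{lem:adjoint}(ii), because every ruling of $Y$ has base $\P^1$. Kawamata--Viehweg vanishing and $L.K_Y=L^2-(2g-2)$ yield
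$$
0\leq h^0(Y,K_Y+L)=1+\tfrac12L.(K_Y+L)=L^2-g+2.
$$
Substituting $L^2\geq g-2$ into \eqref{eqn:h0P} gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
We may assume $h^0(X,-K_X)>0$. A regular surface is not abelian, and all sections of its rulings are rational. So the assumptions of the previous subsection hold in both cases of the theorem. By Lemma~\ref{lem:restriction},
$$
0<h^0(X,-K_X)\leq h^0(C,P).
$$
If $C$ is hyperelliptic, then Lemmas~\ref{lem:bound} and~\ref{lem:rank} and the assumption $g\geq 5$ give
\begin{equation}\label{eqn:hyperelliptic}
h^0(C,P)\leq g+7\leq 3g-2\leq\cork\Phi_C.
\end{equation}

Let $C$ be non-hyperelliptic. If $\delta$ is injective on $H^0(X,-K_X)$, the theorem follows from Proposition~\ref{prop:dichotomy}. Assume it is not. Then $\cork\Phi_C\geq g$ by Propositions~\ref{prop:dichotomy} and~\ref{prop:largecorank}, so we may assume $h^0(C,P)>g$. By Lemma~\ref{lem:bound}, the surface $Y$ is rational and
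$$
g<h^0(C,P)\leq K_Y^2+1\leq 10.
$$
In particular $g\leq 9$. Comparing the dimensions of the source and the target of $\Phi_C$, we also have
$$
\cork\Phi_C\geq 5g-5-\binom{g}{2}.
$$
For $g=5,6$ the right hand side equals $10$, which suffices. There are no smooth plane curves of genus $7$, $8$ or $9$, so in these genera $K_Y^2\leq 8$ and $h^0(C,P)\leq 9$. This excludes $g=9$. It also settles $g=7$, where the right hand side equals $9$.

We are left with $g=8$, $h^0(C,P)=9$ and $K_Y^2=8$. Then $Y$ is a Hirzebruch surface. As $P$ is nonspecial, $\deg P=16$ and $C^2=30$. Let $f\colon Y\to\P^1$ be a ruling, $T_f$ its relative tangent bundle and $n\coloneqq\deg(f|_C)$. In the exact sequence
$$
0\to T_f|_C\to T_Y|_C\to f^*T_{\P^1}|_C\to 0,
$$
the outer terms have degrees $16-2n$ and $2n$. If $G$ denotes a fiber of $f$, then $G^2=T_f^2=0$ and $G.T_f=2$. These two classes span the rational N\'eron--Severi space, so
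$$
30=C^2=(C.G)(C.T_f)=n(16-2n).
$$
Hence $n\in\{3,5\}$, and the two degrees are $6$ and $10$ in some order. Both are smaller than $\deg\omega_C=14$, so $H^0(C,T_Y|_C\otimes\omega_C^{-1})=0$. Since $T_X|_C=T_Y|_C$, the sequence \eqref{eqn:normal} shows that $\delta$ is injective, a contradiction.
\end{proof}

\noindent Finally, we pass from anticanonical sections on the surface to anticanonical sections on the curve.

\begin{corollary}\label{cor:main}
Let $C$ be a smooth curve of genus $g\geq 5$ on a smooth projective surface $X$. Then $\cork\Phi_C\geq h^0(C,-K_X|_C)$ in each of the following cases:
\begin{enumerate}[(i)]
\item $q=0$;
\item $q\geq 1$, the surface $X$ is not birational to an abelian surface, and $\deg(f|_C)\geq 3$ for every ruling $f$ of $X$.
\end{enumerate}
If $C$ is the normalization of a plane curve with $a$ singular points, including infinitely near ones, then $\cork\Phi_C\geq 10-a$.
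\end{corollary}

\begin{proof}
We may assume $h^0(C,P)>0$. Let $Y$ and $L$ be as in Lemma~\ref{lem:adjoint}. The surface $Y$ is not abelian, and $C$ is not a section of a ruling of $Y$. If $L^2>0$, then Theorem~\ref{thm:intro} for $C\subset Y$ and Lemma~\ref{lem:adjoint}(i) give
$$
\cork\Phi_C\geq h^0(Y,-K_Y)\geq h^0(C,P).
$$
If $L^2=0$, then $X$ has a ruling of degree $2$ on $C$. So we are in case (i), and $C$ is hyperelliptic. The inequalities \eqref{eqn:hyperelliptic} use only Lemmas~\ref{lem:bound} and~\ref{lem:rank}, so they apply here as well.

For the last statement, let $X$ be the blow-up of $\P^2$ in the $a$ singular points, so that the strict transform of the plane curve is $C$. Since $h^2(X,-K_X)=h^0(X,2K_X)=0$, Riemann--Roch gives $h^0(X,-K_X)\geq K_X^2+1=10-a$, and Theorem~\ref{thm:intro} applies.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $\Sigma$ be a section of $\mathbb{F}_5$ with $\Sigma^2=5$, and let $C\in|2\Sigma|$ be smooth. Then $C$ is hyperelliptic of genus $4$. The map $\bigwedge^2H^0(\O_{\P^1}(3))\to H^0(\O_{\P^1}(4))$ in the proof of Lemma~\ref{lem:rank} sends $z^i\wedge z^j$ to $(j-i)z^{i+j-1}$, so it is surjective. Hence $\cork\Phi_C=15-5=10$, whereas
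$$
h^0(\mathbb{F}_5,-K_{\mathbb{F}_5})=h^0(\O_{\P^1}(7))+h^0(\O_{\P^1}(2))+h^0(\O_{\P^1}(-3))=11.
$$
So $g_0=5$ is the smallest value that works for all regular surfaces. Sections of rulings must be excluded in every genus. Indeed, any curve $C$ is a section of $X=\P(\O_C\oplus M)$ for every line bundle $M$ on $C$, and $h^0(X,-K_X)\geq h^0(C,M\otimes\omega_C^{-1})$ is unbounded as $\deg M$ grows.
\end{remark}

\begin{thebibliography}{ACGH85}

\bibitem[ACGH85]{ACGH}
E.~Arbarello, M.~Cornalba, P.~A. Griffiths, and J.~Harris, \emph{Geometry of algebraic curves, Vol.~I}, Grundlehren Math. Wiss., vol.~267, Springer, 1985.

\bibitem[BM87]{BM}
A.~Beauville and J.-Y. M\'erindol, \emph{Sections hyperplanes des surfaces K3}, Duke Math. J. \textbf{55} (1987), 873--878.

\bibitem[CDS20]{CDS}
C.~Ciliberto, T.~Dedieu, and E.~Sernesi, \emph{Wahl maps and extensions of canonical curves and K3 surfaces}, J. Reine Angew. Math. \textbf{761} (2020), 219--245.

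\bibitem[CFP12]{CFP}
E.~Colombo, P.~Frediani, and G.~Pareschi, \emph{Hyperplane sections of abelian surfaces}, J. Algebraic Geom. \textbf{21} (2012), 183--200.

\bibitem[CHM88]{CHM}
C.~Ciliberto, J.~Harris, and R.~Miranda, \emph{On the surjectivity of the Wahl map}, Duke Math. J. \textbf{57} (1988), 829--858.

\bibitem[DM92]{DM}
J.~Duflot and R.~Miranda, \emph{The Gaussian map for rational ruled surfaces}, Trans. Amer. Math. Soc. \textbf{330} (1992), 447--459.

\bibitem[Epe84]{Epema}
D.~H.~J. Epema, \emph{Surfaces with canonical hyperplane sections}, CWI Tract, vol.~1, Centrum voor Wiskunde en Informatica, Amsterdam, 1984.

\bibitem[GC26]{Guerrero}
M.~Guerrero-Castillo, \emph{The Wahl map of the normalization of nodal curves on Hirzebruch surfaces}, arXiv:2601.15244, 2026.

\bibitem[GK26]{GK}
S.~Geiger and A.~Kretschmer, \emph{On Green's conjecture for curves on anticanonical surfaces}, arXiv:2611.22997, 2026.

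\bibitem[KM98]{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math., vol.~134, Cambridge University Press, 1998.

\bibitem[L'v92]{Lvovsky}
S.~L'vovsky, \emph{Extensions of projective varieties and deformations. I}, Michigan Math. J. \textbf{39} (1992), 41--51.

\bibitem[Sch91]{Schreyer}
F.-O. Schreyer, \emph{A standard basis approach to syzygies of canonical curves}, J. Reine Angew. Math. \textbf{421} (1991), 83--123.

\bibitem[Voi88]{Voisin}
C.~Voisin, \emph{Courbes t\'etragonales et cohomologie de Koszul}, J. Reine Angew. Math. \textbf{387} (1988), 111--121.

\bibitem[Wah87]{Wahl87}
J.~Wahl, \emph{The Jacobian algebra of a graded Gorenstein singularity}, Duke Math. J. \textbf{55} (1987), 843--871.

\bibitem[Wah90]{Wahl90}
J.~Wahl, \emph{Gaussian maps on algebraic curves}, J. Differential Geom. \textbf{32} (1990), 77--98.

\end{thebibliography}
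\end{document}
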